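\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pee}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
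\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{Adjacencies and Semistable Models for Cusp Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Looijenga described the singularities to which a cusp deforms when its dual cycle has at most five components. For an arbitrary cusp, Engel and Friedman gave a lattice-theoretic criterion for adjacency to a union of rational double points. We determine every configuration of singularities, rational or not, to which an arbitrary cusp is adjacent. The answer is a finite test which compares the dual cycle with one table. We also decide which non-rational configurations occur on a given smoothing component. Finally, we prove the conjecture of Engel and Friedman that the monodromy invariant classifies Type III degenerations of anticanonical pairs, in the stronger form of a Torelli theorem for their central fibers. The proofs use (1) an exact two-form which excludes compact curves away from the dual cycle, (2) explicit deformations of toric partial resolutions, (3) the minimal model program in dimensions two and three, and (4) theorems of Looijenga and of Park and Shin on the periods of smooth fibers.
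\end{abstract}

\maketitle

\section*{Introduction}

The adjacency problem for an isolated singularity $(X,x)$ asks which singularities can appear together on one fiber of a small deformation. Let $(B,0)$ be the base of the semi-universal deformation. We say that $X$ is \textsl{adjacent} to a finite, possibly empty, list $\Sigma$ of singularities if there are points of $B$ arbitrarily close to $0$ whose fibers have exactly the singularities $\Sigma$. If these points can be taken on a given irreducible component $S$ of $B$, we say that $\Sigma$ \textsl{occurs on} $S$. For a rational double point (RDP), the adjacent configurations are found by deleting vertices from the Dynkin diagram. In this paper $X$ is a cusp. A nearby fiber then has at most one non-rational point, which is a cusp or simple elliptic, and its other singularities are RDPs (see \cite{Wahl} and the introduction of \cite{EF}). We record a simple elliptic singularity by its degree only.

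Looijenga \cite{Looij} globalized the deformations of $X$ on an Inoue surface, which also contains the resolution cycle $D=D_1+\dots+D_r$ of the dual cusp. A smoothing of $X$ turns this surface into an anticanonical pair $(Y,D)$, so each smoothing component has a \textsl{type} $[(Y,D)]$. He described the adjacencies for $r\leq 5$. His conjecture that $X$ is smoothable whenever such a pair exists was proved by Gross, Hacking and Keel \cite{GHK} and by Engel \cite{Engel}.

For arbitrary $r$, the main theorem of Engel and Friedman \cite[Theorem 0.9]{EF} says that the RDP configurations occurring on some component of type $[(Y,D)]$ are those given by the good sublattices of $\Lambda=\{D_1,\dots,D_r\}^\perp$. Park and Shin \cite{PS} recently showed that components of the same oriented type are isomorphic, so that they carry the same configurations. They also described the locus of smooth fibers by means of periods. Two things are missing from this picture. To apply the criterion one must know all the deformation types $[(Y,D)]$ and their roots, for which there is no uniform diagram once $r>5$. Moreover, the criterion does not apply to fibers with a non-rational point. Wahl \cite{Wahl} constructed adjacencies between elliptic singularities, and according to \cite{EF} Hacking has shown in unpublished work that there are no others. Engel and Friedman conjectured that the RDPs which accompany an elliptic point are all of type $\sA$.

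Our first theorem supplies both missing parts. It is stated in terms of sequences of integers.

\begin{definition}\label{defseq}
The \textsl{type} of a cycle $D$ is the cyclic sequence $d=(d_1,\dots,d_r)$, where $d_i=-D_i^2$ if $r\geq 2$ and $d_1=2-D^2$ if $r=1$. A \textsl{corner blow-up} is the operation
$$(\dots,a,b,\dots)\mapsto(\dots,a+1,1,b+1,\dots),\qquad\text{or}\qquad (a)\mapsto(a+2,1).$$
We say that $d$ \textsl{dominates} $c$ \textsl{with excess} $(k_1,\dots,k_r)$ if all $k_i\geq 0$ and $(d_i-k_i)$ is obtained from $c$ by corner blow-ups, up to rotation and reversal.

A sequence is \textsl{definite}, or \textsl{semidefinite}, if the intersection form of the cycle is negative definite, or negative semidefinite. A semidefinite $e$ is obtained by corner blow-ups from a unique \textsl{minimal} sequence $c$, that is, one with all $c_i\geq2$. If $c=(2,\dots,2)$ has length $m$, then $X(e)$ denotes a simple elliptic singularity of degree $m$. Otherwise $e$ is definite, and $X(e)$ denotes the cusp whose dual cycle has type $c$.
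\end{definition}

We write $\sA_n,\sD_n,\sE_n$ for the RDPs, with the conventions $\sA_{-1}=\sA_0=\sD_0=\emptyset$, $\sD_2=2\sA_1$ and $\sD_3=\sA_3$.

\begin{theorem}\label{main1}
Let $X$ be a cusp whose dual cycle has type $d$. Then $X$ is adjacent to $\Sigma$ if and only if there is an entry $(c,\Sigma_0)$ of Table~\ref{table} such that $d$ dominates $c$ with some excess $(k_1,\dots,k_r)$, and $\Sigma$ is obtained from
$$\Sigma_0+\sA_{k_1-1}+\dots+\sA_{k_r-1}$$
by deleting a set of vertices, possibly empty, from the Dynkin diagrams of the rational double points.
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|p{0.42\textwidth}|p{0.5\textwidth}|}
\hline
$c$ & possibilities for $\Sigma_0$\\ \hline\hline
any minimal sequence & $X(c)$\\ \hline\hline
$(-7)$, $(-4,-1)$, $(-1,-1,-1)$, and $(a,-a-4)$, $(a,0,-a-2)$, $(a,0,-a,0)$ for $a\in\Z$ & $\emptyset$\\ \hline
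$(-6)$, $(-2,-2)$ & $\sA_1$\\ \hline
$(-4)$ & $\sA_2+\sA_1$\\ \hline
$(-3)$ & $\sA_4$\\ \hline
$(-2)$ & $\sD_5$,\ \ $\sA_3+2\sA_1$\\ \hline
$(-1)$ & $\sE_6$,\ \ $\sA_5+\sA_1$,\ \ $3\sA_2$\\ \hline
$(0)$ & $\sE_7$,\ \ $\sA_7$,\ \ $\sD_6+\sA_1$,\ \ $\sA_5+\sA_2$,\ \ $2\sA_3+\sA_1$\\ \hline
$(1)$ & $\sE_8$,\ \ $\sD_8$,\ \ $\sA_8$,\ \ $\sE_7+\sA_1$,\ \ $\sE_6+\sA_2$,\ \ $\sD_5+\sA_3$,\newline $\sA_7+\sA_1$,\ \ $2\sA_4$,\ \ $\sA_5+\sA_2+\sA_1$\\ \hline
$(a+b-6)$, $(a+b-4,0)$\newline for $a,b\in\{0,2,3,4,\dots\}$ & $\sD_a+\sD_b$\\ \hline
\end{tabular}
\medskip
\caption{The elliptic entries (first row) and the rational entries.}
\label{table}
\end{table}

The cusp need not be smoothable. The test is finite, because $k_i<d_i$ for an elliptic entry and $\sum k_i\leq 12+\sum(d_i-3)$ for a rational one. For example, the cusp $T_{2,3,7}$ has $d=(3)$. Taking the sequences $c\neq d$ of length one, with the first $\Sigma_0$ in each row and with $(a,b)=(9,0)$, we get
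$$\widetilde{\sE}_8,\ \ \sA_9,\ \ \sA_1+\sA_8,\ \ \sA_2+\sA_1+\sA_6,\ \ \sA_4+\sA_5,\ \ \sD_5+\sA_4,\ \ \sE_6+\sA_3,\ \ \sE_7+\sA_2,\ \ \sE_8+\sA_1,\ \ \sD_9.$$
These are the ten maximal proper subdiagrams of Looijenga's diagram $T_{2,3,7}$. The table also has the following immediate consequence, whose first assertion is the conjecture mentioned above.

\begin{corollary}
On a small deformation of a cusp, an elliptic point or a point of type $\sE$ is accompanied only by points of type $\sA$. There are never more than two points of type $\sD_n$, $n\geq4$.
\end{corollary}

Next we sort the non-rational configurations among the smoothing components. Recall that a pair is \textsl{generic} if $Y-D$ contains no smooth rational curve.

\begin{theorem}\label{main2}
Let $S$ be any smoothing component of $X$, and let $(Y,D)$ be a generic pair of the type of $S$. A configuration $\Sigma$ with a non-rational member occurs on $S$ if and only if the following holds. There are pairwise disjoint exceptional curves on $Y$, of which $k_i$ meet $D_i$, such that $e=(d_i-k_i)$ is semidefinite and $\Sigma$ consists of $X(e)$ and a subdiagram of $\sum_i\sA_{k_i-1}$.
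\end{theorem}

With the results of \cite{EF} and \cite{PS} on RDPs, this determines all the configurations on every smoothing component.

Engel and Friedman construct their adjacencies from semistable models, the Type III degenerations of anticanonical pairs. The central fiber $Y_0$ of such a degeneration has a monodromy invariant $\lambda\in\Lambda$ and a period $\bar\varphi_{Y_0}\colon\lambda^\perp\to\C^*$. They prove that every possible $\lambda$ arises \cite[Theorem 0.6]{EF}. By analogy with a theorem of Friedman and Scattone \cite{FS} on $K3$ surfaces, they conjecture that $\lambda$ determines $Y_0$ up to deformation and elementary modifications \cite[Conjecture 5.14]{EF}. This conjecture is part (ii) of our last theorem.

\begin{theorem}\label{main3}
Let $Y_0$ and $Y_0'$ be the central fibers of two Type III degenerations of anticanonical pairs, with monodromy invariants $\lambda$ and $\lambda'$.
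\begin{enumerate}
\item[\rm(i)] $Y_0$ and $Y_0'$ are connected by Type I and Type II modifications if and only if some admissible isometry between the general fibers takes $\lambda$ to $\lambda'$ and $\bar\varphi_{Y_0}$ to $\bar\varphi_{Y_0'}$.
\item[\rm(ii)] Some admissible isometry takes $\lambda$ to $\lambda'$ if and only if $Y_0'$ is obtained from $Y_0$ by a locally trivial deformation through $d$-semistable pairs over a smooth connected base, followed by Type I and Type II modifications.
\end{enumerate}
In both cases the centers of the modifications can be taken disjoint from the Inoue component.
\end{theorem}

The existence half of Theorem~\ref{main1} uses \cite[Theorem 0.9]{EF} for the rational entries and a direct construction for the elliptic ones. Theorems~\ref{main2} and~\ref{main3} also use the description of the smooth fibers in \cite{Looij} and in the preprint \cite{PS}, which is stated below as Theorem~\ref{torelli}.

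The paper is arranged as follows. Section 1 fixes notation and states the results we quote. In Section 2 we show that a nearby fiber has no compact curve disjoint from $D$, and deduce that the non-rational fibers are blown-up Inoue surfaces. Section 3 constructs the elliptic adjacencies. Section 4 runs the minimal model program on the rational fibers and finishes the proof of Theorem~\ref{main1}. Section 5 proves Theorem~\ref{main2} by reading off the limit of an arc from the growth of its periods. Section 6 proves Theorem~\ref{main3}.

\section{Preliminaries}

\subsection{Anticanonical pairs}

Our references are \cite{Friedman} and \cite[\S1]{EF}. A \textsl{pair} $(Y,D)$ is a smooth rational surface with a cycle of rational curves $D\in|-K_Y|$. The cycle is oriented and is labeled compatibly with the orientation. A blow-up at a node of $D$ changes the type by a corner blow-up. A blow-up at a smooth point of $D$ on $D_i$ is called \textsl{internal} and increases $d_i$ by one. In any sequence of such blow-ups, the corner blow-ups can be performed first. If $n$ internal blow-ups take place over one point, the fiber over that point is a chain consisting of an exceptional curve meeting $D$ and an $\sA_{n-1}$ configuration disjoint from $D$. By a \textsl{$-2$-curve} we mean a smooth rational curve disjoint from $D$. The set $R\subseteq\Lambda$ of \textsl{roots} consists of the classes which become $-2$-curves on some deformation of the pair.

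The \textsl{period} $\varphi_Y\colon\Lambda\to\Pic^0D=\C^*$ is given by restricting line bundles to $D$. If $\Omega$ generates $\omega_Y(D)$ and $\gamma$ is the torus around a node, oriented by the orientation of $D$, then by \cite[(3.12)]{Friedman}
\begin{equation}\label{period}
\varphi_Y(\alpha)=\exp\Big(2\pi\sqrt{-1}\,\textstyle\int_\alpha\Omega\big/\int_\gamma\Omega\Big).
\end{equation}
Every homomorphism $\Lambda\to\C^*$ is the period of a pair in the given deformation type.

An isometry between the second cohomology groups of two pairs is \textsl{admissible} if it preserves the classes $[D_i]$ and the nef cones of generic deformations. Such an isometry exists only if the pairs are deformation equivalent \cite[Theorem 5.13]{Friedman}. Parallel transport is admissible. Between generic pairs, an admissible isometry preserves the cone of curves and hence the classes of exceptional curves.

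Suppose that $D$ is definite. Then $\Lambda$ is hyperbolic, and we regard $-\log|\varphi_Y|$ as an element of $\Lambda_\R$. We write $\cB$ for the cone $\cB_{\mathrm{gen}}$ of \cite{EF}. For generic $Y$ it is the interior in $\Lambda_\R$ of the set of nef classes in $\Lambda_\R$. It is nonempty and convex, and its elements have positive square and positive degree on every exceptional curve not contained in $D$.

A negative definite sublattice $\Upsilon\subseteq\Lambda$ is \textsl{good} if it is spanned by roots and there is a homomorphism $\varphi\colon\Lambda\to\C^*$ with $\ker\varphi\cap R=\Upsilon\cap R$.

\begin{theorem}[{\cite[Theorem 0.9]{EF}}]\label{EFmain}
Let $(Y,D)$ be a pair whose cycle is dual to $X$, and let $\Upsilon\subseteq\Lambda$ be good. Then $X$ is adjacent to the RDP configuration given by the root system $\Upsilon\cap R$.
\end{theorem}

The next lemma is standard; compare \cite[\S9]{EF}.

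\begin{lemma}\label{good}
Let $(Y,D)$ be a pair.
\begin{enumerate}
\item[\rm(i)] If $\beta\in\Lambda$, $\beta^2=-2$ and $\varphi_Y(\beta)=1$, then $\beta$ or $-\beta$ is effective.
\item[\rm(ii)] A negative definite lattice $\Upsilon$ spanned by $-2$-curves $C_1,\dots,C_n$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $L$ have class $\beta$ and suppose that $h^0(L^{-1})=0$. By duality $H^2(L(-D))=H^2(L)=0$. Thus $H^1(L)$ surjects onto $H^1(L|_D)=H^1(\cO_D)=\C$. Since $\chi(L)=0$, we get $h^0(L)>0$.

(ii) Let $\Upsilon'$ be the saturation of $\Upsilon$. A very general extension $\varphi$ of $\varphi_Y|_{\Upsilon'}$ to $\Lambda$ has $\Upsilon\subseteq\ker\varphi\subseteq\Upsilon'$. By (i), a root in $\ker\varphi$ is up to sign the class of an effective divisor $\sum a_jC_j+P$, where $P$ contains no $C_j$. The class of $P$ lies in $\Upsilon_\Q$ and $P\cdot C_j\geq0$ for all $j$. By negative definiteness this class is a nonpositive combination of the $C_j$. Hence $P=0$ and the root lies in $\Upsilon$.
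\end{proof}

\subsection{The Inoue surface and its deformations}

Let $V_0$ be a hyperbolic Inoue surface containing the resolution cycle $D'$ of $X$ and the dual cycle $D$. Then
$$V_0-D-D'=(\mathbb{H}\times\C)/(N\rtimes\langle A\rangle),$$
where $N\subseteq\R^2$ is a lattice of real translations and $A=\operatorname{diag}(\rho,\rho^{-1})$ with $\rho>1$. Write $z_j=x_j+\sqrt{-1}y_j$ for the coordinates. The function $\tau=y_1y_2$ is proper on the quotient, and tends to $+\infty$ at $D'$ and to $-\infty$ at $D$. The form $\Omega_0=dz_1\wedge dz_2$ generates $\omega_{V_0}(D+D')$, and $\int_\gamma\Omega_0$ is real and nonzero. As in \cite{PS}, we orient $D$ so that $\int_\gamma\Omega_0<0$, and call this the \textsl{standard orientation}.

Let $Z_0$ be the contraction of $D'$. By \cite[III, \S2]{Looij}, the deformations of $(Z_0,D)$ which keep $D$ constant have a universal family $\mathcal{Z}\to B$, and this family induces the semi-universal deformation of $X$. It is a product near $D$, and its fibers satisfy $\omega_{Z_s}\cong\cO(-D)$ and $h^1(\cO_{Z_s})=h^2(\cO_{Z_s})=0$. We shrink $B$ whenever necessary. By openness of versality, $(B,s)$ is the product of a smooth germ and the deformation spaces of the singular points of $Z_s$. So these points can be deformed independently, and adjacencies can be composed.

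The translation group $G=(A-1)^{-1}N/N$ acts on $Z_0$, hence on $\mathcal{Z}\to B$. It has order $\tr A-2=|\det(D_i\cdot D_j)|$ and embeds in $\Aut^0D=(\C^*)^r$.

\subsection{Periods of smooth fibers}

\begin{theorem}[{\cite[Theorem 0.5, Definition 3.13, Remark 8.8]{EF}}]\label{arc}
Let $(\Delta,0)\to(B,0)$ be an arc with smooth general fiber. After a finite base change, the periods of the fibers are $\varphi_t(\alpha)=t^{\lambda\cdot\alpha}h_\alpha(t)$, where the $h_\alpha$ are holomorphic units and $\pm\lambda\in\cB\cap\Lambda$.
\end{theorem}

Let $S$ be a smoothing component of type $[(Y,D)]$. A \textsl{marking} of a smooth fiber $Z_s$ over $S$ is an admissible isometry $H^2(Y;\Z)\to H^2(Z_s;\Z)$. For $\nu\in\cB$, set
$$T(\nu)=\{\varphi\in\Hom(\Lambda,\C^*):-\log|\varphi|\in\nu+\cB\text{ and }\varphi(\beta)\neq1\text{ for all }\beta\in R\}.$$

\begin{theorem}[Looijenga, Park--Shin]\label{torelli}\leavevmode
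\begin{enumerate}
\item[\rm(i)] For every neighborhood $U$ of $0$ in $S$ there is a $\nu\in\cB$ with the following property. Every holomorphic map $\Delta^*\to T(\nu)$ is, after a finite base change, the period map of a marked family of smooth fibers induced by a holomorphic map $\Delta^*\to U$.
\item[\rm(ii)] Let $s,s'\in B$ be sufficiently close to $0$, with $Z_s$ and $Z_{s'}$ smooth. If an admissible isometry identifies their periods, then $s'\in G\cdot s$.
\end{enumerate}
\end{theorem}

For $r\geq4$, part (i) follows from \cite[Proposition 5.9 and Theorem III]{PS}. These say that the period map on marked smooth fibers is a finite surjective covering over certain regions, each containing some $T(\nu)$, and that the regions correspond to a neighborhood basis of $0$. Part (ii) is \cite[Proposition 4.3]{PS} combined with \cite[Lemmas 3.2 and 3.3]{PS}.

For $r\leq3$, the cusp is a hypersurface and $S=B$. Looijenga \cite[Chapter III]{Looij} identifies $B$, by the period map, with a neighborhood of the vertex in a partial compactification of $(\Lambda_\R+\sqrt{-1}\cB)/(\Lambda\rtimes\Gamma)$. Here $\Gamma$ is the group of admissible isometries, which in this case is the Weyl group. Hence the period map on marked smooth fibers is a covering of degree $[\Lambda^\vee:\Lambda]$ near $0$, and (i) follows. Since the Milnor fiber is simply connected, the multidegree map $\Pic Y\to\Z^r$ is onto, and so $[\Lambda^\vee:\Lambda]=|G|$. An element of $G$ fixing a marked fiber fixes a line bundle on $D$ of every multidegree, and is therefore trivial. Thus $G$ is transitive on the fibers of the covering, which is (ii).

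\section{The geometry of the nearby fibers}

\subsection{An exact form}

The following proposition is related to \cite[III(2.12)]{Looij} and \cite[Proposition 9.8]{EF}, and for $r\geq4$ part (ii) also follows from \cite{PS}. We need part (i) for the non-rational fibers as well, so we give a direct proof.

\begin{proposition}\label{nocurves}
For all $s\in B$ sufficiently close to $0$:
\begin{enumerate}
\item[\rm(i)] $Z_s-D$ contains no compact curve.
\item[\rm(ii)] If $Z_s$ is smooth, then $-\log|\varphi_{Z_s}|$ is nef for the standard orientation.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth function $f$ on $\R$ such that $f'>0$ and $\tau^2f'<2$ everywhere, $f'=\tau^{-2}$ for $|\tau|\geq1$, and $f(1)=-1$. Then $f=-1/\tau$ for $\tau\geq1$ and $f=-1/\tau-\kappa$ for $\tau\leq-1$, where $\kappa>0$ because $f$ is increasing. The form
$$\theta=\frac{2\,dx_1}{y_1}+f(\tau)(y_2\,dx_1-y_1\,dx_2)$$
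is invariant under $N\rtimes\langle A\rangle$. For a form $\theta=-\sum p_j(y)\,dx_j$ and a tangent vector $\xi=(\xi_1,\xi_2)\in\C^2$, one has $d\theta(\xi,\sqrt{-1}\xi)=\sum_{j,l}(\partial p_j/\partial y_l)\operatorname{Re}(\xi_j\bar\xi_l)$. In our case $\partial p_2/\partial y_1=f+\tau f'=-\partial p_1/\partial y_2$, so the mixed terms cancel and
$$d\theta(\xi,\sqrt{-1}\xi)=\frac{2-\tau^2f'}{y_1^2}\,|\xi_1|^2+y_1^2f'\,|\xi_2|^2.$$
Thus $d\theta$ is positive on every complex tangent line. With $d^cu=\sum(u_{x_j}dy_j-u_{y_j}dx_j)$, we have
$$\theta=\begin{cases}d^c(-\log|\tau|)&\text{for }\tau\geq1,\\ d^c(-\log|\tau|)+\kappa(y_1dx_2-y_2dx_1)&\text{for }\tau\leq-1,\end{cases}$$
and $d(y_1dx_2-y_2dx_1)=\im\Omega_0$.

At both ends, $-\log|\tau|$ is strictly plurisubharmonic and tends to $-\infty$. Choose a local embedding $\zeta\colon(X,x)\to(\C^M,0)$ and a constant $K\gg0$. Near $x$, replace $-\log|\tau|$ by its regularized maximum with $\|\zeta\|^2-K$. Near $D$, replace it by its regularized maximum with $-K$. The new form $\theta$ equals $d^c\|\zeta\|^2$ near $x$ and satisfies $d\theta=\kappa\im\Omega_0$ near $D$. The form $d\theta$ is nonnegative on all complex lines. It is positive on them outside a small neighborhood $O$ of $D$, which we may take to be relatively compact in the region where $\mathcal{Z}$ is a product.

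Extend $\theta$ to $Z_s-D$ as follows. Near $x$ use $d^c\|\zeta\|^2$ and an embedding of the family in $\C^M\times B$. Near $\overline O$ use the product structure. On the compact region between them use local trivializations and a partition of unity. Positivity on that region is an open condition, so all the properties above persist for small $s$.

A compact curve in $Z_s-D$ is not contained in $O$, since $O-D$ is the complement of a point in a Stein space. So $d\theta$ would have positive integral over the curve, contrary to Stokes' theorem. This proves (i).

For (ii), let $\Omega_s$ be the generator of $\omega_{Z_s}(D)$ with the same residue along $D$ as $\Omega_0$. Then $\Omega_0-\Omega_s$ is holomorphic near $D$, so $\eta=d\theta-\kappa\im\Omega_s$ extends to a smooth closed form on $Z_s$. Its integral is zero on each $D_i$ and positive on every other curve. Hence $[\eta]$ is a nef class in $\Lambda_\R$. A class $\alpha\in\Lambda$ is represented by a cycle in $Z_s-D$, so $[\eta]\cdot\alpha=-\kappa\im\int_\alpha\Omega_s$. Since $\int_\gamma\Omega_s<0$, formula \eqref{period} shows that $-\log|\varphi_{Z_s}|$ is a positive multiple of $[\eta]$.
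\end{proof}

In particular, every smooth fiber is a generic pair.

\begin{corollary}\label{orient}
For the standard orientation, the class $\lambda$ of Theorem~\ref{arc} lies in $\cB$. Moreover $V_0$, with its labeled and oriented cycle $D$, is determined up to isomorphism by the type of $D$ read in the standard orientation.
\end{corollary}

\begin{proof}
The class $\lambda$ is the limit of the nef classes $\log|\varphi_t|/\log|t|$, which fixes its sign. In the toric description of a neighborhood of $D$, the components correspond to vectors $u_j\in N$ with $u_{j-1}+u_{j+1}=d_ju_j$. So the type determines $N$, the group $\langle A\rangle$, and the quadrant $\{y_1>0>y_2\}$ spanned by the $u_j$. The standard orientation of $D$ determines the orientation $dy_1\wedge dy_2$ of $N_\R$. This tells us which edge of the quadrant is $\{y_2=0\}$, and so determines the half-plane $\{y_1>0\}$ and the surface $V_0$.
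\end{proof}

\subsection{Fibers with an elliptic point}

We use Nakamura's theorem \cite{Nakamura} on minimal surfaces of class VII. If such a surface contains two cycles of rational curves, it is a hyperbolic Inoue surface, and the two cycles are dual. If it contains a cycle of rational curves and an elliptic curve, it is a parabolic Inoue surface: the cycle has type $(2,\dots,2)$, of length $m$ say, and the elliptic curve has square $-m$. In both cases the surface has no other curves.

\begin{proposition}\label{ellfibers}
Suppose that $Z_s$ has a non-rational point, and let $V$ be its minimal resolution. There are morphisms $V\to V_e\to V_c$ such that:
\begin{enumerate}
\item[\rm(i)] $V_c$ is a hyperbolic or parabolic Inoue surface, on which the image of $D$ has minimal type $c$;
\item[\rm(ii)] $V_e\to V_c$ consists of corner blow-ups of this cycle, leading to a cycle of type $e$;
\item[\rm(iii)] $V\to V_e$ consists of $k_i=d_i-e_i$ internal blow-ups on the $i$th component, for each $i$.
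\end{enumerate}
The singularities of $Z_s$ are $X(e)$ and one $\sA_{n-1}$ for each point of $V_e$ over which $n$ blow-ups take place.
\end{proposition}

\begin{proof}
Let $D^*$ be the exceptional curve over the non-rational point. It is a cycle or a smooth elliptic curve, and $-K_V=D+D^*$. Hence $V$ has Kodaira dimension $-\infty$, and $h^1(\cO_V)=1$ by the Leray spectral sequence. A surface birationally ruled over an elliptic curve contains no cycle of rational curves, so $V$ is of class VII.

An exceptional curve has intersection number one with $D+D^*$. So the map from $V$ to its minimal model $V_c$ is a composite of corner and internal blow-downs, and the images of $D$ and $D^*$ remain disjoint. Nakamura's theorem gives (i). If some point on the image of $D^*$ were blown up, then $V$ would contain a smooth rational $(-1)$-curve disjoint from $D$. The minimal resolution $V\to Z_s$ does not contract such a curve, and this contradicts Proposition~\ref{nocurves}(i). We obtain (ii) and (iii), and we see that $D^*$ contracts to $X(c)=X(e)$.

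The remaining curves on $V$ disjoint from $D$ are those in the $\sA_{n-1}$ chains. By Proposition~\ref{nocurves}(i) all of them are contracted in $Z_s$.
\end{proof}

\section{Construction of the elliptic adjacencies}

Let $e$ be semidefinite, and extend it periodically to a sequence indexed by $\Z$. Let $N_e$ be the lattice of integer solutions $v=(v_j)_{j\in\Z}$ of
$$v_{j-1}+v_{j+1}=e_jv_j,$$
identified with $\Z^2$ by $v\mapsto(v_0,v_1)$. Let $A_e$ be the shift $(v_0,v_1)\mapsto(v_r,v_{r+1})$. A corner blow-up inserts the term $v_j+v_{j+1}$ in each solution, and changes neither the pair $(N_e,A_e)$ nor the set of positive solutions. The usual toric description of cusps and their duals (see \cite[III, \S2]{Looij}) therefore gives the following facts, whether or not $e$ is minimal.

If $e$ is definite, then $A_e$ has eigenvectors $u^\pm$ which are positive solutions, with eigenvalues $\rho^{\pm1}$, $\rho>1$. Let $\sigma_e$ be the open cone they span. Then $X(e)$ is the germ at infinity of $(N_{e,\R}+\sqrt{-1}\sigma_e)/(N_e\rtimes\langle A_e\rangle)$. For minimal $e$, the functionals $v\mapsto v_j$ on $\sigma_e$ are the rays of the fan of the dual cusp. The Wronskian $u^-_ju^+_{j+1}-u^-_{j+1}u^+_j$ is independent of $j$, and is positive because $u_j^+/u_j^-\to\infty$. Hence
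\begin{equation}\label{cone}
\sigma_e=\{v:\det(v,A_ev)>0,\ v_0>0\}.
\end{equation}
If $e$ is not definite, there is a positive periodic solution, and $A_e-1$ is $m$ times a primitive nilpotent matrix, where $m$ is the degree of $X(e)$.

Wahl \cite{Wahl} obtained elliptic adjacencies by deforming resolutions and blowing down. We follow the same idea, using a partial resolution with a single exceptional curve. The local deformation is of the kind familiar from \cite{KSB}.

\begin{proposition}\label{step}
Let $e$ be semidefinite, and let $d$ be obtained by adding $k\geq1$ to one entry of $e$. Then $d$ is definite, and $X(d)$ is adjacent to $X(e)+\sA_{k-1}$.
\end{proposition}

\begin{proof}
A null vector for $e$ has no zero entry, so $d$ is definite. We may assume that $d_r=e_r+k$. Then
$$A_d=\begin{pmatrix}1&0\\k&1\end{pmatrix}A_e.$$
In particular $A_d$ and $A_e$ have the same upper right entry, which we call $p$.

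There is a primitive positive solution $v\in N_e$ with $v_0=v_r$. If $e$ is not definite, take the periodic one. If $e$ is definite, the rational line $v_0=v_r$ contains the point $(1-\rho^{-1})u^+/u^+_0+(\rho-1)u^-/u^-_0$ of $\sigma_e$, and we take $v\in\sigma_e$. Write $v=(n,a)$ with $n>0$. Then
$$A_ev=(n,a+w),\qquad A_dv=(n,a+w+kn),$$
where $w>0$ if $e$ is definite and $w=0$ otherwise. By \eqref{cone}, $v\in\sigma_d$.

\smallskip\noindent\emph{The partial resolution.} The fan with rays $A_d^jv$, $j\in\Z$, defines a partial resolution $W\to X(d)$. Its exceptional curve $C$ is rational with one node. The surface $W$ is smooth away from the node, where it is the toric germ of the cone $\langle v,A_dv\rangle$. Passing to the sublattice $n\Z\oplus\Z$ presents this germ as
$$\{\xi\eta=\zeta^{w+kn}\}/\mu_n,\qquad C=\{\zeta=0\}.$$
Here $\mu_n$ acts on $(\xi,\eta,\zeta)$ with weights $(-a,a+w,1)$, all prime to $n$.

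Put $w'=w+kn$ and $\delta=\det(v,A_dv)=nw'$. In the infinite toric chain, consecutive curves have intersection number $1/\delta$. The relation $A_d^{-1}v+A_dv=(\tr A_d)v$ shows that each curve has square $-\tr A_d/\delta$. Thus $C^2=(2-\tr A_d)/\delta=\det(A_d-1)/\delta$. Applying $A_d-1$ to the vectors $v$ and $(0,1)$ gives $n\det(A_d-1)=-w'p$. Therefore
\begin{equation}\label{square}
C^2=-p/n^2.
\end{equation}

\smallskip\noindent\emph{The deformation.} Near the node, consider the family
$$\{\xi\eta=\zeta^w(\zeta^n-t)^k\}/\mu_n,\qquad \mathcal{C}=\{\zeta=0\}.$$
This family of pairs is trivialized by $(\xi,\zeta)$ where $\xi\neq0$ and by $(\eta,\zeta)$ where $\eta\neq0$. We can therefore glue it, near an annulus in each branch of $C$, to the trivial family over the rest of a neighborhood of $C$. The result is a flat deformation $\cW\to\Delta$ of the germ $(W,C)$. It carries a $\Q$-Cartier divisor $\mathcal{C}$, whose fibers $C_t$ are irreducible compact curves of arithmetic genus one with $C_t^2=C^2$. For $t\neq0$, the only singularity of $W_t$ off $C_t$ is the $\sA_{k-1}$ at $\xi=\eta=0$, $\zeta^n=t$.

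By \cite{Riem}, the family has a $1$-convex representative, $h^1(\cO_{W_t})$ is upper semicontinuous, and the Remmert reductions of the $W_t$ form a flat family if this number is constant. We have $h^1(\cO_W)=1$, because $W$ has only rational singularities. Also $h^1(\cO_{W_t})\geq h^1(\cO_{C_t})=1$. So the family blows down to a deformation of $X(d)$. Since $C^2<0$, the divisor $-\mathcal{C}$ is ample relative to the blow-down. Hence $C_t$ is the only curve contracted in $W_t$.

\smallskip\noindent\emph{The elliptic point.} Suppose that $w>0$. For $t\neq0$, the curve $C_t$ is rational with one node, and at the node $(W_t,C_t)$ is the toric germ of the cone $\langle v,A_ev\rangle$. The partial resolution of $X(e)$ defined by $v$ has the same germ at its node. By the computation of \eqref{square} applied to $A_e$, its exceptional curve also has square $-p/n^2$. Resolving the two surfaces thus gives cycles of the same type, and $C_t$ contracts to $X(e)$.

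Suppose that $w=0$. Then $C_t$ is a smooth elliptic curve in the smooth locus of $W_t$. We have $(A_e-1)u=\pm m\det(v,u)v$ for all $u$, so $p=\pm mn^2$. By \eqref{square}, $C_t^2=-m$, as required.
\end{proof}

\begin{corollary}\label{ellexist}
If $e$ is semidefinite, $d$ is definite, and $k_i=d_i-e_i\geq0$ for all $i$, then $X(d)$ is adjacent to $X(e)$ together with any subdiagram of $\sum\sA_{k_i-1}$.
\end{corollary}

\begin{proof}
Pass from $d$ to $e$ by lowering one entry at a time. All the intermediate sequences are semidefinite. At each step apply Proposition~\ref{step} to the elliptic point, keeping the RDPs already obtained. This is possible by openness of versality. Finally deform the RDPs to the given subdiagram.
\end{proof}

\section{Rational double point adjacencies}

When there are no singularities, the argument below is the reduction to minimal pairs of \cite{FM}. The description of the extremal contractions of a surface with RDPs is well known (see \cite[\S3]{KeelMcK}), and we recall the short proofs.

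\begin{lemma}\label{mfs}
Let $\overline Y$ be a projective rational surface with only RDPs, and let $D$ be an anticanonical cycle of type $c$ in its smooth locus. Suppose that $\overline Y$ has Picard number one, or has a map to $\Pee^1$ with irreducible fibers and general fiber $\Pee^1$. Let $\Sigma_0$ be the list of its singularities. Then $(c,\Sigma_0)$ is a rational entry of Table~\ref{table}. Conversely, for every rational entry there is a pair of type $c$ which contains a configuration $\Sigma_0$ of $-2$-curves.
\end{lemma}

\begin{proof}
Suppose first that $\overline Y$ is smooth. On $\Pee^2$ the cycles have types $(-7)$, $(-4,-1)$ and $(-1,-1,-1)$. On $\F_n$, suppose that $D$ contains two sections, meeting in $j\leq2$ points. Then the rest of $D$ consists of $2-j$ fibers, and the squares of the sections add up to $2j$. This gives $(a,-a-4)$, $(a,0,-a-2)$ and $(a,0,-a,0)$. All values of $a$ occur: for $a\geq0$ take the negative section of $\F_a$, and up to symmetry the other cases $(-1,-3)$, $(-2,-2)$, $(-1,0,-1)$ lie on $\F_1$ or $\F_0$. If instead $D$ contains an irreducible bisection, then $c=(-6)$ or $(-4,0)$. This is the last row of the table with $a=b=0$.

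Now let $\overline Y$ be singular, with minimal resolution $Y$. Consider first the fibered case. A reducible fiber $F$ of $Y$ has exactly one component which is not a $-2$-curve. It is an exceptional curve, and it has multiplicity two because $K_Y\cdot F=-2$. If it meets two other components, then $F$ is a chain of three curves. Otherwise its contraction gives a shorter fiber of the same kind. By induction, the $-2$-curves in $F$ form a $\sD_a$ with $a\geq2$.

A section contained in $D$ would meet $F$ in a component of multiplicity one, hence in a $-2$-curve, which is impossible. So $D$ is a nodal bisection, or the union of a smooth bisection and one smooth fiber. Each reducible fiber gives a ramification point of the normalized bisection over $\Pee^1$, so there are at most two such fibers. Thus $\Sigma_0=\sD_a+\sD_b$ and $D^2=8-a-b$, which means that $c=(a+b-6)$ or $(a+b-4,0)$. To realize these entries, start from a general cycle of the same shape on $\Pee^1\times\Pee^1$. Blow up $a$ and $b$ times over the two points where a fiber is tangent to the bisection.

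Finally let $\overline Y$ have Picard number one, and let $H$ be the ample generator of the numerical classes of Cartier divisors. If $D$ is reducible, write $D_1\equiv aH$ and $D-D_1\equiv bH$. Then $abH^2=2$, so $D^2=8$ or $9$. Since $\overline Y$ is singular, it is the quadric cone, with $c=(-2,-2)$ and $\Sigma_0=\sA_1$.

If $D$ is irreducible, let $n$ be the rank of $\Sigma_0$. Then $D^2=9-n>0$ and $c=(n-7)$. For $n=1$ we again have the quadric cone. For $n\geq2$, the surface $Y$ is an $n$-fold blow-up of $\Pee^2$, and the vectors of square $-2$ span $\Lambda_\Q$. This excludes $n=2$. For $n\geq3$ these vectors form the root system $\sE_n$, where $\sE_3=\sA_2+\sA_1$, $\sE_4=\sA_4$ and $\sE_5=\sD_5$. As $D$ is nef and big, an effective class in $\Lambda$ is a sum of $-2$-curves. By Lemma~\ref{good}(i), the $-2$-curves are therefore a basis of the subsystem $\{\beta:\varphi_Y(\beta)=1\}$. By \cite{BdS}, the subsystems of rank $n$ cut out by one character are exactly those obtained by deleting one vertex from the extended Dynkin diagram of each irreducible factor. These are the entries listed for $c=(-4),\dots,(1)$. They all occur, since every character is a period.
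\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The subdiagrams of $\sA_{k-1}$ are the sums $\sum\sA_{n_j-1}$ with $\sum n_j=k$. So for configurations with a non-rational member, the theorem follows from Proposition~\ref{ellfibers} and Corollary~\ref{ellexist}.

Suppose that $Z_s$ has only RDPs. Its minimal resolution has irregularity zero and a nonzero effective anticanonical divisor, so it is rational, and $Z_s$ is projective. Run the minimal model program on $Z_s$. A step contracts a curve whose strict transform $E$ on the minimal resolution is an exceptional curve. If $E\subseteq D$, the step is a corner blow-down in the smooth locus.

Otherwise $E\cdot D=1$. The curve $E$ and the $-2$-curves connected to it which lie over singular points form a negative definite configuration. Hence $E$ meets at most one of these $-2$-curves, and meets it once: if not, a divisor $C+2E+C'$, possibly with $C=C'$, would have nonnegative square. Contracting $E$ and repeating, we see that the configuration is the chain produced by $n$ internal blow-ups over one point. The step thus removes one $\sA_{n-1}$ and lowers one entry of the type by $n$. In both cases the new cycle is anticanonical and lies in the smooth locus.

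Since $K=-D$ is never nef, the program ends with a surface as in Lemma~\ref{mfs}, corresponding to an entry $(c,\Sigma_0)$. Reversing the steps, and performing the corner blow-ups first, we see that $d$ dominates $c$. The excess $k_i$ is the sum of the numbers $n$ over the steps taken on $D_i$. So the singularities of $Z_s$ have the required form.

Conversely, suppose that $d$ dominates the sequence $c$ of a rational entry, with excess $(k_i)$. Take the pair given by Lemma~\ref{mfs}, perform the corner blow-ups, and then make $k_i$ internal blow-ups over one point of the $i$th component. The result is a pair of type $d$ containing a configuration $\Sigma_0+\sum\sA_{k_i-1}$ of $-2$-curves. Every subconfiguration spans a good sublattice by Lemma~\ref{good}(ii), and Theorem~\ref{EFmain} gives the adjacency.
\end{proof}

\section{Adjacencies on a given smoothing component}

Let $(\widehat Y,\widehat D)$ be a pair whose type is minimal. We call $\hat\lambda\in\Lambda(\widehat Y)$ \textsl{positive} if $\widehat D$ is definite and $\hat\lambda\in\cB(\widehat Y)$, or if $\widehat D$ is not definite and $\hat\lambda$ is a positive multiple of $[\widehat D]$.

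\begin{lemma}\label{face}
Let $(Y,D)$ be generic, let $\pi\colon(Y,D)\to(\widehat Y,\widehat D)$ be a composite of internal and corner blow-downs, and let $\hat\lambda$ be positive. Then $\pi^*\hat\lambda$ is a nonzero nef class in $\Lambda$. An exceptional curve $E\not\subseteq D$ is orthogonal to it if and only if $\pi$ contracts $E$.
\end{lemma}

\begin{proof}
The pair $\widehat Y$ is generic, so $\hat\lambda$ is nef. If $E$ is not contracted, then $\pi(E)$ meets $\widehat D$ and is not contained in it. When $\widehat D$ is not definite this gives $\hat\lambda\cdot\pi(E)>0$. When $\widehat D$ is definite, $\hat\lambda\cdot\pi(E)=0$ would make $\pi(E)$ an exceptional curve, by the Hodge index theorem and adjunction. This is impossible for $\hat\lambda\in\cB(\widehat Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We begin with a construction. Let $\Delta\to S$ be an arc with smooth general fiber $Y_t$, whose central fiber $Z_s$ has a non-rational point. After a base change, resolve the RDPs of $Z_s$ simultaneously, and call the resulting family $\mathcal{V}\to\Delta$. The exceptional curves of Proposition~\ref{ellfibers} lie in the smooth locus of its central fiber. By Kodaira's stability theorem they deform, and they can be contracted in the family one after another. We get a family $\widehat{\mathcal{V}}\to\Delta$ which smooths the surface $V_c$ with $D^*$ contracted. On the general fibers we get a morphism $\pi_t\colon Y_t\to\widehat Y_t$. It consists of $k_i$ internal blow-downs on $D_i$ for each $i$, followed by corner blow-downs, where the $k_i$ are the numbers attached to $Z_s$ in Proposition~\ref{ellfibers}. Since $Y_t$ is generic, the internal blow-downs contract pairwise disjoint exceptional curves.

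Every $s\in S$ lies on an arc in $S$ with smooth general fiber. So the construction and Proposition~\ref{ellfibers} prove that the condition is necessary.

Conversely, let $E_{ij}$, $1\leq j\leq k_i$, be curves on $Y$ as in the theorem. Contract them, and then contract components of the cycle until its type is minimal. Let $\lambda\in\Lambda$ be the pullback of a positive class. By Lemma~\ref{face}, the $E_{ij}$ are exactly the exceptional curves orthogonal to $\lambda$. Fix a relatively compact neighborhood $U$ of $0$ in $S$, and let $\nu$ be as in Theorem~\ref{torelli}(i).

\smallskip\noindent\emph{Choice of the periods.} The permutations of the classes $E_{ij}$ with $i$ fixed are realized by moving the blown-up points, so they preserve $\cB$. By averaging and scaling, we find a class $\nu_1\in\nu+\cB$ orthogonal to all the differences $E_{ij}-E_{ij'}$. Choose $\xi\in\Lambda_\R$ orthogonal to no root, and put
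$$\varphi_t(\alpha)=t^{\lambda\cdot\alpha}\exp\big((t\xi-\nu_1)\cdot\alpha\big).$$
We claim that $\varphi_t\in T(\nu)$ for small $t\neq0$. We have $-\log|\varphi_t|=w_t:=\nu_t-\log|t|\,\lambda$, where $\nu_t=\nu_1-(\operatorname{Re}t)\xi$ stays in a compact subset of $\nu+\cB$. Since $\lambda$ is nef, $w_t\in\nu+\cB$, and $w_t^2\to\infty$ as $t\to0$. Suppose that $\varphi_t(\beta)=1$ for a root $\beta$. Then $\beta$ lies in the negative definite space $w_t^\perp$, and the Cauchy--Schwarz inequality there gives
$$(\beta\cdot\lambda)^2\leq2\,\frac{(\lambda\cdot w_t)^2-\lambda^2w_t^2}{w_t^2}=2\,\frac{(\lambda\cdot\nu_t)^2-\lambda^2\nu_t^2}{w_t^2}.$$
For small $t$ the right side is less than $1$. Thus $\beta\cdot\lambda=0$ and $\beta\cdot\nu_t=0$. Only finitely many roots are orthogonal to some point of a compact subset of $\cB$. For each of them $\varphi_t(\beta)$ is a nonconstant holomorphic function on $\Delta$, so it differs from $1$ for small $t\neq0$. This proves the claim.

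After a base change, which multiplies $\lambda$ by a positive integer, $\varphi_t$ is the period of a marked family $Y_t$ induced by a map $\Delta^*\to U$. This map is bounded, so it extends to $\Delta$. Let $s\in\overline U$ be the image of $0$.

\smallskip\noindent\emph{The limit fiber.} If $Z_s$ had only RDPs, a simultaneous resolution would show that $\varphi_t$ converges in $\Hom(\Lambda,\C^*)$. This is false because $\lambda\neq0$. So the construction above applies. Let $E$ be an exceptional curve of $Y_t$ contracted by $\pi_t$. The classes of $E$ and of the $D_i$ extend to line bundles on $\mathcal{V}$, and hence so does a positive multiple $\alpha\in\Lambda$ of the orthogonal projection of $E$ to $\Lambda_\Q$. Then $\varphi_t(\alpha)$ converges in $\C^*$, so $\lambda\cdot E=0$. It follows that $\lambda=\pi_t^*\hat\lambda$ for a nonzero nef class $\hat\lambda\in\Lambda(\widehat Y_t)$.

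The class $\hat\lambda$ is positive. If the cycle on $\widehat Y_t$ is not definite, this follows from the Hodge index theorem. If it is definite, then $\widehat{\mathcal{V}}$ smooths a cusp on a hyperbolic Inoue surface. Its period on a class $\alpha$ is $\varphi_t(\pi_t^*\alpha)$, which has order $\hat\lambda\cdot\alpha$ in $t$. So $\pm\hat\lambda\in\cB(\widehat Y_t)$ by Theorem~\ref{arc}, and the sign is $+$ because $\hat\lambda$ is nef.

By Lemma~\ref{face}, the exceptional curves contracted by $\pi_t$ are exactly the $E_{ij}$. Hence the elliptic point of $Z_s$ is $X(e)$. Moreover, $\varphi_t(E_{ij}-E_{ij'})$ is the ratio in $\C^*$ of the two corresponding blown-up points of $D_i$, and it tends to $1$. In the central fiber, the $k_i$ blow-ups on $D_i$ therefore lie over a single point. By Proposition~\ref{ellfibers}, $Z_s$ has the singularities $X(e)+\sum\sA_{k_i-1}$.

The deformation spaces of RDPs are smooth, so every irreducible component of $(B,s)$ contains all the deformations which are trivial at the elliptic point. Hence every subdiagram of $\sum\sA_{k_i-1}$ appears together with $X(e)$ over points of $S$ near $s$. As $U$ was arbitrary, the proof is complete.
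\end{proof}

\begin{example}
Let $d=(4,2^9)$, where $2^9$ stands for nine entries equal to $2$. The other semidefinite sequences $e\leq d$ are $(3,2^9)$ and $(2^{10})$. By Theorem~\ref{main1}, the nontrivial adjacencies with an elliptic point are the cusp $X(3,2^9)$, and a simple elliptic singularity of degree $10$ with or without an $\sA_1$.

Two deformation types with this cycle are described in \cite[Example 5.15]{EF}. In the first, there are no roots, and $\cB$ is a sector whose walls have positive square. A wall is cut out by an exceptional curve whose contraction leaves the cycle definite. So $X(3,2^9)$ occurs on the components of this type, while no RDP does. In the second, there are roots, $\Lambda$ is anisotropic, and $\cB$ is the whole positive cone. Every nonzero nef class in $\Lambda$ then lies in $\cB$, so Lemma~\ref{face} forces all $k_i=0$. Thus $\sA_1$ occurs on the components of this type, while no elliptic singularity other than $X$ does.
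\end{example}

\section{Classification of Type III degenerations}

\subsection{Type III degenerations and their periods}

We recall \cite[Definition 2.1]{EF}. A Type III degeneration $(\cY,\mathcal{D})\to\Delta$ has smooth total space, satisfies $K_\cY=-\mathcal{D}$, and has anticanonical pairs as its general fibers. The central fiber $Y_0=\bigcup V_i$ is reduced with normal crossings. The component $V_0$ is an Inoue surface, which meets the others along $D'$. The normalization of each other component, with its double locus, is an anticanonical pair. The dual complex triangulates the sphere, loops and multiple edges being allowed. The two self-intersection numbers of a double curve add up to $-2$ if the curve is smooth, and to $0$ if it is nodal. The surfaces $Y_0$ which arise are the $d$-semistable Type III anticanonical pairs.

As in \cite{EF}, we orient $D$ so that the monodromy invariant $\lambda$ lies in $\cB$. By Corollary~\ref{orient} this is the standard orientation. Let $\lambda^\perp$ be the orthogonal complement of $\lambda$ in $\Lambda$; it is negative definite. We use the following facts from \cite{EF}.
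\begin{enumerate}
\item[(a)] The smoothing space of $Y_0$ is smooth, its discriminant is a smooth hypersurface $\{t=0\}$, and every transverse disk gives a Type III degeneration. On this space $\varphi(\alpha)=t^{\lambda\cdot\alpha}h_\alpha$ with $h_\alpha$ a unit. The restriction $\varphi|_{\lambda^\perp}$ extends holomorphically, takes the value $\bar\varphi_{Y_0}$ at the origin, and is a submersion from the discriminant to $\Hom(\lambda^\perp,\C^*)$ (Theorem 2.26, Proposition 8.7, Remark 8.8, and the proof of Proposition 8.9).
\item[(b)] There is a locally trivial deformation of $Y_0$ through $d$-semistable pairs, over a torus, in which $\bar\varphi$ takes every value in $\Hom(\lambda^\perp,\C^*)$ (Theorem 8.3).
\item[(c)] $H^1(\cO_{Y_0})=0$, every line bundle on $Y_0$ extends uniquely to $\cY$, and the class of the extension on $Y_t$ is orthogonal to $\lambda$ (Lemma 2.12, Corollary 2.13, Proposition 3.9).
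\item[(d)] By Shepherd-Barron's theorem \cite{SB}, there is a contraction $\cY\to\overline{\cY}$ onto a deformation of $(Z_0,D)$, which sends $\bigcup_{i>0}V_i$ to $x$. A curve contracted in a general fiber has a class $\beta\in\lambda^\perp$ with $\beta^2=-2$ and $\varphi_t(\beta)\equiv1$ (Theorem 9.7, Proposition 9.8).
\item[(e)] The flop of a curve in $Y_0$ with normal bundle $\cO(-1)^{\oplus2}$ has Type 0, I or II according as the curve misses the double locus, meets it properly, or lies in it. A flop of Type 0 does not change $Y_0$. The other two change its components by internal and by corner blow-ups and blow-downs respectively (Definition 4.1, Proposition 4.2).
\end{enumerate}
By (e), flopping a curve disjoint from $V_0$ gives another Type III degeneration.

We call $\cY$ \textsl{transverse} if $\varphi_t(\beta)$ has nonzero derivative at $t=0$ for each of the finitely many $\beta\in\lambda^\perp$ with $\beta^2=-2$. This condition depends only on the family over $\Delta^*$, so flops preserve it. If it holds, then by (d) the map $\cY\to\overline{\cY}$ is a crepant resolution of the isolated singular point $x$.

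\subsection{Factorization into flops}

Factorizations of the following kind go back to Shepherd-Barron \cite{SB} and Koll\'ar \cite{Kollar}, and the termination argument is Shokurov's. Two points need care here. Our models need not be projective over $\overline{\cY}$, and the Inoue component must not be modified.

\begin{lemma}\label{floplemma}
Let $\cY$ be transverse and let $\cU\subseteq\cY$ be open. Let $f\colon\cU\to\cT$ be a proper bimeromorphic morphism to a normal space, whose exceptional set is a compact subset of $\bigcup_{i>0}V_i$. Assume that a positive multiple of $V_0\cap\cU$ is pulled back from $\cT$. Let $\cW\subseteq\cT\times\Pee^M$ be closed, normal and bimeromorphic to $\cT$. Assume that $\cU\dashrightarrow\cW$ is an isomorphism in codimension one and also outside a compact set. Then this map becomes a morphism after finitely many flops of Types 0, I and II, along curves which are contracted in $\cT$ and disjoint from $V_0$.
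\end{lemma}

\begin{proof}
Let $|H|$ be the linear system on $\cU$ which defines the map to $\Pee^M$. It has no fixed component. Suppose that $H\cdot C<0$ for an irreducible curve $C$ contracted by $f$. A general member of $|H|$ restricts to an effective divisor on every normalized component of $Y_0\cap\cU$. Hence every lift of $C$ to such a component has negative square.

If $C$ is a double curve, it is therefore smooth, with square $-1$ on both sides. In particular it is not a component of $D'$, and it is the center of a Type II flop. If $C$ is not a double curve, adjunction leaves two cases. It may be an exceptional curve meeting the double locus once, and then it is the center of a Type I flop.

Otherwise $C$ is a $-2$-curve in the smooth locus of $Y_0$, and its normal bundle in $\cY$ is an extension of $\cO$ by $\cO(-2)$. If the extension were split, $C$ would lift modulo $t^2$ to a Cartier divisor disjoint from $\mathcal{D}$. By (c), its class $\beta\in\lambda^\perp$ would satisfy $\varphi_t(\beta)\equiv1\bmod t^2$, contrary to transversality. So the normal bundle is $\cO(-1)^{\oplus2}$, and $C$ is the center of a Type 0 flop.

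In all cases $C\not\subseteq V_0$ and $V_0\cdot C=0$, so $C$ is disjoint from $V_0$. Flop $C$. The hypotheses still hold, and we can repeat.

To see that the process stops, let $F$ run over the exceptional divisors over $\cU$. Let $k_F$ be the discrepancy of $F$, let $m_F$ be the order along $F$ of the base ideal of $|H|$, and put $a_F=k_F-m_F/n$. Choose $n$ so that $a_F\geq0$ for the finitely many $F$ on a fixed resolution of the base ideal. Then $a_F\geq1$ for all other $F$, so $\sum_F\max(0,1-a_F)$ is a finite sum and lies in $\frac1n\Z_{\geq0}$. Let $F_C$ be the exceptional divisor of the blow-up of $C$. The flop leaves each $k_F$ unchanged and adds $(H\cdot C)\ord_F(F_C)\leq0$ to $m_F$. Since $C$ is in the base locus, $a_{F_C}<1$, and the flop increases $a_{F_C}$ strictly. So the sum decreases at each step.

We reach a model on which $H$ is $f$-nef. Take a resolution of the base ideal, with maps $p$ to $\cU$ and $q$ to $\cW$, and write $p^*H=q^*\cO(1)+E$. The divisor $E$ is effective, $q$-exceptional and $q$-nef. By the negativity lemma $E=0$. Thus $|H|$ has no base points, and $\cU\to\cW$ is a morphism.
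\end{proof}

\begin{proposition}\label{flops}
Let $\cY$ and $\cY'$ be transverse Type III degenerations with the same contraction $\overline{\cY}$. Then $\cY\dashrightarrow\cY'$ is a composite of flops of Types 0, I and II along curves disjoint from $V_0$.
\end{proposition}

\begin{proof}
Let $\mathcal{X}$ be a small Stein neighborhood of $x$ in $\overline{\cY}$, with preimages $\cU$ and $\cU'$. These are crepant resolutions of $\mathcal{X}$, so they are isomorphic in codimension one.

We first show that $\cO_\cU(nV_0)$ is globally generated for large $n$. Since $\omega_\cU$ is trivial, $H^1(\cO_\cU)=0$ by Grauert--Riemenschneider vanishing. By adjunction, the restriction of $\cO_\cU(nV_0)$ to $\widetilde X=V_0\cap\cU$ is $\omega_{\widetilde X}^{n}$. As $\widetilde X$ is the minimal resolution of $X$, its canonical class is relatively nef. Hence $H^1(\omega_{\widetilde X}^{n})=0$ for $n\geq1$, and $\omega_{\widetilde X}^{n}$ is globally generated for large $n$. By induction $H^1(\cO_\cU(nV_0))=0$ for all $n\geq0$, so sections lift from $\widetilde X$ to $\cU$. This gives generation along $V_0$, and elsewhere it is clear.

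The same holds on $\cU'$, and the spaces of sections on $\cU$ and $\cU'$ coincide. Finitely many of these sections, including the equation of $nV_0$, map $\cU$ and $\cU'$ onto the same subspace of $\mathcal{X}\times\Pee^M$. Let $\cT$ be its normalization. Then $\cU$ and $\cU'$ are crepant resolutions of $\cT$, and on both of them $nV_0$ is pulled back from $\cT$.

The threefold $\cT$ has canonical singularities. By Reid's theorem \cite[Theorem 6.23]{KM}, there is a projective crepant morphism $\cW\to\cT$ with $\cW$ terminal. The exceptional divisors of $\cW$, $\cU$ and $\cU'$ over $\mathcal{X}$ are in each case exactly the divisors of discrepancy zero. So the three spaces are isomorphic in codimension one. By Lemma~\ref{floplemma}, after flops of the permitted kind we may assume that $\cU$ and $\cU'$ are both small resolutions of $\cW$.

They then differ over finitely many points of $\cW$. Over a small Stein neighborhood of such a point, $\cU'\to\cW$ is projective: its fiber is a curve, and a union of small disks of dimension two transverse to the components of that curve is a relatively ample divisor. Apply Lemma~\ref{floplemma} over each of these neighborhoods. After further flops, $\cU\to\cU'$ is a morphism. It is a small bimeromorphic morphism of manifolds, hence an isomorphism.
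\end{proof}

\subsection{The Torelli theorem for central fibers}

\begin{proof}[Proof of Theorem~\ref{main3}]
A Type I or II modification is induced by a flop of a smoothing, which does not change the family over $\Delta^*$. By (a), that family determines $\lambda$ and $\bar\varphi$. By (a) and openness of versality, a locally trivial deformation through $d$-semistable pairs is locally induced from the discriminant of a smoothing space. It therefore preserves $\lambda$ under parallel transport. Thus modifications and deformations give admissible isometries with the stated properties.

Now suppose that an admissible isometry identifies $\lambda$ with $\lambda'$ and $\bar\varphi_{Y_0}$ with $\bar\varphi_{Y_0'}$. Write $\Lambda=\lambda^\perp\oplus\Z\alpha_0$ with $\ell=\lambda\cdot\alpha_0>0$. Choose a holomorphic arc $\chi_t$ in $\Hom(\lambda^\perp,\C^*)$ such that $\chi_0=\bar\varphi_{Y_0}$, and such that $\chi_t(\beta)$ has nonzero derivative at $0$ whenever $\beta^2=-2$.

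On the smoothing space of $Y_0$, multiply the equation $t$ of the discriminant by an $\ell$th root of $h_{\alpha_0}$, so that $\varphi(\alpha_0)=t^\ell$. By (a), the map $(\varphi|_{\lambda^\perp},t)$ is a submersion. Lifting the arc $(\chi_t,t)$, we obtain a transverse Type III degeneration $\cY$ with central fiber $Y_0$ and periods
$$\varphi_t|_{\lambda^\perp}=\chi_t,\qquad\varphi_t(\alpha_0)=t^\ell.$$
In the same way we obtain a degeneration $\cY'$ with central fiber $Y_0'$ and the same periods.

By Corollary~\ref{orient}, we may identify the two Inoue components, compatibly with the labels and orientations of $D$. The contractions of $\cY$ and $\cY'$ are then induced by arcs $b,b'\colon(\Delta,0)\to(B,0)$ with smooth general fibers. By Theorem~\ref{torelli}(ii), $b'(t)\in G\cdot b(t)$ for all small $t\neq0$. Since $G$ is finite and the arcs are holomorphic, $b'=g\circ b$ for a single $g\in G$. The contractions are therefore isomorphic over $\Delta$, by an isomorphism which preserves each $D_i$.

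By Proposition~\ref{flops}, $\cY$ and $\cY'$ are connected by flops along curves disjoint from $V_0$. Those of Type 0 do not change the central fiber. So $Y_0$ and $Y_0'$ are connected by modifications of Types I and II, and (i) is proved.

Finally, suppose only that an admissible isometry takes $\lambda$ to $\lambda'$. By (b), we can deform $Y_0$ over a torus, through $d$-semistable pairs, to a pair $Y_0''$ whose period corresponds to $\bar\varphi_{Y_0'}$. Part (i) applied to $Y_0''$ and $Y_0'$ gives (ii).
\end{proof}

\end{document}
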